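# The Oka Principle on Infinite Dimensional Stein Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed direct submanifold of a pseudoconvex open set in a Banach space with a Schauder basis. We prove that maps from $M$ to any Oka manifold satisfy the Oka principle, with approximation, interpolation, and parameters. The same holds for lifts through Oka maps, and for sections of bundles with Oka fiber and Lie structure group.

## 1. Introduction

Function theory on a finite dimensional Stein manifold has a linear part, governed by Cartan's Theorems A and B, and a nonlinear part, governed by the Oka principle. The latter was developed by Grauert and Gromov [Gra, Gro], and took its present form in Forstnerič's theorem [F1]. A finite dimensional complex manifold $Y$ is called Oka if holomorphic maps to $Y$ from neighborhoods of compact convex sets in $\mathbb C^n$ can be approximated on those sets by entire maps. The theorem says that holomorphic maps from Stein manifolds to such $Y$ can be constructed, extended, and approximated whenever topology permits.

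The linear theory has been carried over to Banach spaces by Lempert and Patyi [L1–2, LP, P3–4]. It holds on the manifolds called Stein in [L3], namely closed direct submanifolds of pseudoconvex open sets in Banach spaces with a Schauder basis. Much less is known about the nonlinear theory. The closest results we are aware of are Patyi's. In [P1] he resolves topologically trivial cocycles with values in a Banach–Lie group, under a Runge type hypothesis that he verifies for solvable groups. In [P2] he shows that topologically trivial Banach vector bundles are holomorphically trivial.

In this paper we prove the Oka principle on all Stein manifolds $M$ in the sense of [L3], for all Oka targets $Y$. Every continuous map $M\to Y$ is homotopic to a holomorphic one. The spaces of holomorphic and of continuous maps have the same weak homotopy type. A holomorphic map from a direct submanifold extends holomorphically if it extends continuously. Thus an approximation property that involves only $\mathbb C^n$ already controls maps from, say, Hilbert space. No group structure or spray on $Y$ is assumed, and some Oka manifolds have no dominating spray [K]. Our main result, Theorem 4.2, also covers lifts through Oka maps and sections of bundles whose structure group is a finite dimensional Lie group. In particular it covers all holomorphic fiber bundles with compact Oka fiber.

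A classical way to construct holomorphic maps in a space with a basis is to work on finite dimensional slices and compose with the coordinate projections $\pi_n$, see [GK]. The difficulty for us is that the map to be lifted or extended depends on infinitely many variables, and its compositions with $\pi_n$ need not converge uniformly on any open set. We work instead on Lempert's ball bundles [L1]. We show in Lemma 3.4 that if the balls are small, the data of the problem factor *exactly* through a finite dimensional Stein manifold. The factorization uses nonlinear polynomials, chosen to suit the data. In section 5 we transfer the whole problem on a ball bundle, topology included, to finite dimensions and solve it there. The result is Theorem 4.3, from which the main theorem follows by exhaustion.

Passing to the hull of the joint range of finitely many functions is an idea from the theory of Banach algebras [AC]; see [BH, Br] for Oka principles in that setting. In Lemma 3.4 we patch plurisubharmonic functions in the manner of Demailly and Poletsky [De, Po].

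For the standard facts on finite dimensional Stein manifolds and on holomorphy in Banach spaces that we use, see [F3] and [M].

## 2. Oka maps

In sections 2, 3, and 5 manifolds are finite dimensional and second countable, and $d$ denotes the distance of a complete Riemannian metric. Given maps $h\colon E\to B$ and $g\colon Z\to B$, a *lift* of $g$ is a continuous $f\colon Z\to E$ with $hf=g$.

**Definition 2.1.** A holomorphic submersion $h\colon E\to B$ is an *Oka map* if it is a Hurewicz fibration with the following property. Let $S$ be a reduced Stein space, $C\subset S$ a holomorphically convex compact set, $V\subset S$ a closed analytic subset, and $g\colon S\to B$ holomorphic. Let $f$ be a lift of $g$, holomorphic near $C$, with $f|V$ holomorphic. Then for every $\varepsilon>0$ there is a homotopy of lifts $f^t$, from $f^0=f$ to a holomorphic $f^1$, such that each $f^t$ equals $f$ on $V$, is holomorphic near $C$, and satisfies $d(f^t,f)<\varepsilon$ on $C$.

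This is equivalent to the usual definition, and the property is local over $B$; see [F2] and [FL, §6]. By [F1], $Y$ is an Oka manifold precisely when the map from $Y$ to a point is an Oka map.

**Lemma 2.2.** *Let $S\subset\mathbb C^k$ be a closed complex submanifold and $F\colon S\to Y$ a holomorphic submersion. On a neighborhood of the graph of $F$ in $\mathbb C^k\times Y$ there is a holomorphic map $\rho$ into $S$ such that*
$$F\rho(x,y)=y,\qquad \rho(s,F(s))=s\quad\text{for } s\in S.$$
*The same is true in the smooth category.*

*Proof.* Let $\sigma$ be a holomorphic retraction of a neighborhood of $S$ on $S$, and let $\nu\subset TS\subset S\times\mathbb C^k$ be a holomorphic subbundle complementary to $\operatorname{Ker}dF$. The map $(s,v)\mapsto(s,F\sigma(s+v))$ sends a neighborhood of the zero section of $\nu$ biholomorphically on a neighborhood of the graph of $F$ in $S\times Y$. Write its inverse as $(s,y)\mapsto(s,v(s,y))$, and put $\rho(x,y)=\sigma\big(\sigma(x)+v(\sigma(x),y)\big)$. The smooth case is identical. ∎

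Given an Oka map $h\colon E\to B$, embed $E$ properly in some $\mathbb R^k$ and apply the smooth version to $h$. By Tietze's theorem, a lift of $g$ given on a closed subset of a metric space then extends to a neighborhood. Also, where two lifts $f,f'$ are sufficiently close, they are joined by the lifts
$$[f,f']_t=\rho\big((1-t)f+tf',\,g\big),\qquad 0\le t\le1, \tag{2.1}$$
which equal $f$ wherever $f=f'$.

**Proposition 2.3.** *Let $h\colon E\to B$ be an Oka map, $Z$ a metric space, and $C\subset Z$ closed.*

(a) *Given a continuous $g\colon Z\times[0,1]\to B$, any lift on $(Z\times\{0\})\cup(C\times[0,1])$ extends to $Z\times[0,1]$.*

(b) *Suppose there is a homotopy $\omega^t\colon Z\to Z$ with $\omega^1=\mathrm{id}$, $\omega^0(Z)\subset C$, and $\omega^t(C)\subset C$. Given a continuous $g\colon Z\to B$, any lift $f$ on $C$ extends to $Z$. Any two extensions are joined by a homotopy of lifts that is constant on $C$.*

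*Proof.* (a) Extend the lift to a lift $f$ on a neighborhood. Choose a continuous $\chi\colon Z\to[0,1]$, equal to $1$ on $C$, such that $f(x,t)$ is defined for $t\le\chi(x)$. As $h$ is a fibration, $g(x,\min\{\chi(x)+t,1\})$ has a lift $f^*(x,t)$ with $f^*(x,0)=f(x,\chi(x))$. The required extension is $f(x,t)$ for $t\le\chi(x)$, and $f^*(x,t-\chi(x))$ for $t\ge\chi(x)$.

(b) Apply (a) to $g\omega^t$ and its partial lift $f\omega^t$, then set $t=1$. This gives an extension. The second claim is the first one applied to $Z\times[0,1]$ and its subset $(Z\times\{0,1\})\cup(C\times[0,1])$. ∎

## 3. Tubes and tame maps

Fix a pseudoconvex open $D\subset\mathbb C^n$, its intersection $V$ with a linear subspace, and a continuous $r\colon D\to(0,\infty)$ with $-\log r$ plurisubharmonic. Fix also a Banach space $W$ and a compact set $\Lambda\subset\mathbb R^l\subset\mathbb C^l$ of parameters.

If $K\subset D$ is compact and holomorphically convex, and $s>0$, the set
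$$T=T(K,s)=\{(\lambda,z,w)\in\Lambda\times K\times W:\ \|w\|\le sr(z)\}$$
is called a *tube*. An *enlargement* of $T$ is a set
$$\{(\lambda,z,w)\in\Lambda\times K^+\times W:\ \|w\|<s^+r(z)\},$$
where $K^+\Subset D$ is an open neighborhood of $K$ and $s^+>s$. We say that a point lies *over* a subset of $D$, or of $\mathbb C^l\times D$, if its coordinate $z$, respectively $(\lambda,z)$, belongs to that subset.

A *regular* map from $T$ to a complex manifold is a continuous map on some enlargement that is holomorphic in $(z,w)$ and has relatively compact range. Identities between regular maps, including identities "over $V$", are required to hold on an enlargement. If $a\colon T\to\mathbb C^k$ is regular, Cauchy's estimates show that any neighborhood of $\overline{a(T)}$ contains the image of an enlargement. Hence $Fa$ is regular whenever $F$ is holomorphic near $\overline{a(T)}$.

The *hull* of a relatively compact subset of a Stein manifold means the holomorphically convex hull of its closure. It coincides with the plurisubharmonic hull. A closed analytic set contains the hull of each of its compact subsets. We shall often use the following two elementary facts.

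**(H)** *A holomorphic map between Stein manifolds sends the hull of a set into the hull of its image. Any neighborhood of the hull of a compact set $C$ contains the hull of some neighborhood of $C$.*

Let $H_k$ be the Banach space of continuous functions on $\Lambda\times W$ that are $k$-homogeneous polynomials in $w$, normed by the supremum for $\|w\|\le1$. A *model map* is a map
$$\Phi(\lambda,z,w)=\big(\lambda,z,\varphi_1(\lambda,w),\dots,\varphi_m(\lambda,w)\big)\in D_\Phi=\mathbb C^l\times D\times\mathbb C^m,$$
where $\varphi_j\in H_{k_j}$ and $k_j\ge1$. We *refine* $\Phi$ by adding further components $\varphi_j$. Any finitely many model maps have a common refinement. We write $\hat T=\hat T_\Phi$ for the hull of $\Phi(T)$ in $D_\Phi$.

**Lemma 3.1.** *Let $T=T(K,s)$.*

(a) *Given a regular function $a$ on $T$ and $\delta>0$, there are a model map $\Phi$ and $q\in\mathcal O(D_\Phi)$ with $|q\Phi-a|<\delta$ on $T$. If $a$ vanishes over $V$, then $q$ can be chosen to vanish over $V$.*

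(b) *Given a regular function $a$ on $T(K\cap V,s)$, there is a regular function on $T$ that agrees with it over $V$.*

*Proof.* Let $D'$ be a Stein manifold and $H$ a Banach space. Then $\mathcal O(D',H)=\mathcal O(D')\hat\otimes H$, and this tensor product preserves surjections of Fréchet spaces. Hence $H$-valued holomorphic functions extend from closed submanifolds of $D'$. Similarly, if $D'\subset D$ and $V=\{z_1=\dots=z_j=0\}$, those that vanish on $D'\cap V$ can be written $\sum_{i\le j}z_ib_i$ with holomorphic $b_i$. Finally, by the Oka–Weil theorem, an $H$-valued function holomorphic near $K$ is a uniform limit on $K$ of finite sums $\sum c_i(z)\varphi_i$, with $c_i\in\mathcal O(D)$ and $\varphi_i\in H$.

In both (a) and (b), expand $a=\sum_k a_k(z)(\lambda,w)$ in homogeneous polynomials of $w$, on an enlargement given by $K^+$ and $s^+$. By Cauchy's formula $a_k\colon K^+\to H_k$ is holomorphic, and
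$$\|a_k(z)\|\le(s^+r(z))^{-k}\sup|a|. \tag{3.1}$$

(a) The series converges uniformly on $T$. So it suffices to approximate finitely many $a_k$ as above, after writing them as $\sum z_ib_i$ if they vanish on $V$. The elements of $H_0=C(\Lambda)$ that occur are approximated by polynomials in $\lambda$.

(b) Let $D'$ be a pseudoconvex neighborhood of $K$ with $D'\cap V\subset K^+$, and let $H$ be the $l^1$ sum of the $H_k$. Consider the pseudoconvex set
$$\{(z,t)\in D'\times\mathbb C:\ |t|<s^+r(z)\}.$$
By (3.1), $(t^ka_k(z))_k$ is a holomorphic $H$-valued function on its submanifold $z\in V$. Extend this function to the whole set, and let $\tilde a_k(z)$ be the coefficient of $t^k$ in the $k$th component of the extension. For $s<s_1<s^+$, Cauchy's estimates give $\|\tilde a_k(z)\|\le\text{const}\,(s_1r(z))^{-k}$ near $K$. Therefore $\sum\tilde a_k$ is the required function. ∎

For $t\in\mathbb C$ and $\zeta=(\lambda,z,\xi)\in D_\Phi$, put $t\cdot\zeta=(\lambda,z,t^{k_1}\xi_1,\dots,t^{k_m}\xi_m)$.

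**Lemma 3.2.** *The set $\hat T$ lies over $\Lambda\times K$, and $t\cdot\hat T\subset\hat T$ for $|t|\le1$. If $\zeta_0\in\hat T$ lies over $(\lambda_0,z_0)$ and $\Lambda'$ is a neighborhood of $\lambda_0$, then $\zeta_0$ is in the hull of the image of the part of $T$ over $\Lambda'\times\{z_0\}$.*

*Proof.* The first sentence follows from (H), because $\Lambda\times K$ is holomorphically convex and $t\cdot\Phi(T)\subset\Phi(T)$.

For an entire function $q(\lambda,\xi)$, let $\|q\|_z$ be the supremum of $|q\Phi|$ on the part of $T$ over $z$. Suppose first that $q$ is a polynomial with $q(t\cdot\zeta)=t^kq(\zeta)$. Then $r(z)^{-k}\|q\|_z$ is independent of $z$, and $|q|r^{-k}$ is plurisubharmonic on $D_\Phi$. Hence $|q(\zeta_0)|\le\|q\|_{z_0}$.

A general polynomial is a sum $q=q_0+\dots+q_k$ of such polynomials, and $\|q_j\|_{z_0}\le\|q\|_{z_0}$ by Cauchy's estimates. Thus $|q(\zeta_0)|\le(k+1)\|q\|_{z_0}$. Applying this to the powers of $q$ removes the factor $k+1$. The resulting inequality passes to entire functions. We apply it to $q\exp\big(-\nu\sum_j(\lambda_j-\lambda_{0j})^2\big)$ and let $\nu\to\infty$. Since $\Lambda\subset\mathbb R^l$, in the limit only $\lambda\in\Lambda'$ contribute to the supremum. ∎

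**Definition 3.3.** A regular map $f\colon T\to Y$ is *tame* if $f=Fa$, where $a\colon T\to S$ is a regular map into a finite dimensional Stein manifold and $F\colon S\to Y$ is holomorphic.

We can always arrange that $F$ is a submersion. Indeed, by Siu's theorem [S] the graph of $F$ has a Stein neighborhood in $S\times Y$. We replace $S$ by this neighborhood, $a$ by $(a,f)$, and $F$ by the projection on $Y$. We can further take $S$ to be a closed submanifold of some $\mathbb C^k$.

Call a subset of $Y$ *small* if it is relatively compact in an open set biholomorphic to a convex domain. Products of small sets are small.

**Lemma 3.4.** *Let $f\colon T\to Y$ be regular, defined on an enlargement $T^+$ of $T=T(K,s)$. Suppose each point of $\Lambda\times K$ has a neighborhood such that $f$ maps the part of $T^+$ over it to a small set. Then $f$ is tame.*

*Proof.* After replacing $T$ by a slightly larger tube, it suffices to find a model map $\Phi$ and a Stein open set $S\subset D_\Phi\times Y$ in which $(\Phi,f)(T)$ is relatively compact.

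Write $x=(\lambda,z)$. Choose finitely many polydiscs $O_i'\Subset O_i\Subset O_i''\Subset\mathbb C^l\times K^+$, with the $O_i'$ covering $\Lambda\times K$. If they are small enough, over a neighborhood of $\overline{O_i''}$ the map $f$ takes values in a compact subset $Q_i$ of a chart $\psi_i\colon Y_i\to\mathbb C^{\dim Y}$, where $\psi_i(Y_i)$ and $\psi_i(Q_i)$ are convex. Fix $c>0$ so that the closed $2c$-neighborhood of $Q_i$ lies in $Y_i$ for all $i$.

Given $\delta>0$, multiply $\psi_if$ by a cutoff function of $\lambda$ and apply Lemma 3.1a over a closed polydisc. We obtain a single model map $\Phi$ and holomorphic maps $q_i$ on $D_\Phi$ such that $|q_i\Phi-\psi_if|<\delta$ on the part of $T$ over $O_i''$.

The compact set
$$\{(\psi_i(y),\psi_j(y)):\ y\in Q_i\cap Q_j\}$$
is polynomially convex. Indeed, it is the intersection of the convex set $\psi_i(Q_i)\times\psi_j(Q_j)$ with a closed submanifold of the convex domain $\psi_i(Y_i)\times\psi_j(Y_j)$. By Lemma 3.2 and (H), $(q_i,q_j)$ maps the part of $\hat T$ over $\overline O_i\cap\overline O_j$ into any prescribed neighborhood of this set, once $\delta$ is small. How small $\delta$ must be does not depend on $\Phi$.

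Hence, given $\eta\in(0,c/2)$, we can choose $\delta$, then $\Phi$, and then a Stein neighborhood $S_0$ of $\hat T$ lying over $\bigcup O_i'$, with the following properties:

- The map $f_i=\psi_i^{-1}q_i$ is defined on the part of $S_0$ over $\overline O_i$, with values within $\eta$ of $Q_i$.
- $d(f_i,f_j)<\eta$ on the part of $S_0$ over $\overline O_i\cap\overline O_j$.
- $d(f_i\Phi,f)<\eta$ on the part of $T$ over $\overline O_i$.

Let $\mathcal N$ be the open set of those $(\zeta,y)\in S_0\times Y$ for which $d(y,f_i(\zeta))<c$ whenever $\zeta$ lies over $\overline O_i$. On its part over $\overline O_i$ define
$$u_i(\zeta,y)=\log\big(|\psi_i(y)-q_i(\zeta)|^2+\eta^2\big).$$
Using $\zeta$ and $\psi_i(y)-q_i(\zeta)$ as coordinates, we see that $u_i$ is plurisubharmonic and $u_i+|\zeta|^2$ is strictly so. The charts $\psi_i$ are bi-Lipschitz on compact sets. So there is $A>0$, independent of $\eta$ and $\Phi$, such that over $\overline O_i\cap\overline O_j$
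$$\big|u_i-\log\big(d(y,f_j(\zeta))^2+\eta^2\big)\big|\le A .$$
In particular $|u_i-u_j|\le2A$ there.

Choose smooth functions $\chi_i(x)\ge0$, compactly supported in $O_i$ and equal to $3A$ on $O_i'$. Choose $A_1$ so that each $\chi_i+A_1|x|^2$ is plurisubharmonic. On $\mathcal N$ put
$$u=\max_{i:\,x\in O_i}\big(u_i+\chi_i(x)\big)+A_1|x|^2 .$$
The $i$th term does not attain the maximum when $x$ is near $\partial O_i$. Therefore $u$ is continuous and plurisubharmonic, and $u+|\zeta|^2$ is strictly plurisubharmonic. With $A_2$ independent of $\eta$ and $\Phi$, we have over $\overline O_j$
$$\big|u-\log\big(d(y,f_j(\zeta))^2+\eta^2\big)\big|\le A_2 . \tag{3.2}$$

Let $b=\log(c^2/4)-A_2$ and $S=\{u<b\}\subset\mathcal N$. By (3.2), $d(y,f_j(\zeta))<c/2$ on $S$. Since $\eta<c/2$, the points of $S$ whose coordinate $\zeta$ is in a given compact subset of $S_0$ form a relatively compact subset of $\mathcal N$. Thus, if $u_0$ is a continuous plurisubharmonic exhaustion function of $S_0$, then
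$$(b-u)^{-1}+u+|\zeta|^2+u_0(\zeta)$$
is a continuous strictly plurisubharmonic exhaustion function of $S$. By [N], $S$ is Stein.

Finally, on $(\Phi,f)(T)$ we have $\zeta\in\hat T$ and $u\le\log(2\eta^2)+A_2$. For small $\eta$ this bound is less than $b$, and then $(\Phi,f)(T)\Subset S$. ∎

## 4. The Oka principle

Following [L3], we call a complex Banach manifold $M$ *Stein* if it is biholomorphic to a closed direct submanifold of a pseudoconvex open set in a Banach space with a Schauder basis. Here "direct" means that the tangent spaces are complemented. A compact $K\subset M$ is holomorphically convex if for each $x\in M\setminus K$ there is $\varphi\in\mathcal O(M)$ with $|\varphi(x)|>\sup_K|\varphi|$. From the linear theory we need the following.

**Theorem 4.1** (Lempert, Patyi). *Let $\Omega$ be a pseudoconvex open set in a Banach space with a Schauder basis.*

(a) *Every locally bounded function $\Omega\to\mathbb R$ is dominated by a continuous plurisubharmonic function.*

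(b) *$H^1(\Omega,\mathcal E)=0$ for the sheaf $\mathcal E$ of sections of any locally trivial holomorphic Banach bundle.*

(c) *Every closed direct submanifold of $\Omega$ is the zero set of a holomorphic map from $\Omega$ to a Banach space, and is a holomorphic retract of a pseudoconvex neighborhood.*

Part (a) is [P4, Theorem 1.1]. Given (a), part (b) is contained in [P2, Theorem 1.3], and part (c) in [P3, Theorem 1.4]; see also [LP].

Let $h\colon E\to B$ be an Oka map of finite dimensional manifolds. Suppose it is equivariant for holomorphic actions of a finite dimensional complex Lie group $G$. If $P\to M$ is a holomorphic principal $G$-bundle, $h$ induces a map of the associated bundles
$$E_P=P\times_GE\longrightarrow B_P=P\times_GB.$$
Fix a holomorphic section $g$ of $B_P$, and a metric that induces the topology of $E_P$. A *family of lifts* is a continuous map $f\colon\Lambda\times M\to E_P$ such that each $f(\lambda,\cdot)$ lifts $g$. As before, $\Lambda\subset\mathbb R^l$ is compact. We call the family holomorphic on an open set if each $f(\lambda,\cdot)$ is.

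There are two principal cases. When $G$ is trivial, we are lifting a holomorphic map $M\to B$ to $E$. When $B$ is a point, we are dealing with sections of a bundle whose fiber $E$ is an Oka manifold. Our main result is the following.

**Theorem 4.2.** *Let $M$ be a Stein Banach manifold, $K\subset M$ a holomorphically convex compact set, and $N\subset M$ the zero set of a holomorphic map to a Banach space. Either set may be empty. Let $f$ be a family of lifts of $g$, holomorphic on a neighborhood $U$ of $K\cup N$, and let $k\in\mathbb N$.*

*Then there is a neighborhood $U_0$ of $K$ such that for every $\varepsilon>0$ there is a homotopy $f^t$ of families of lifts, $f^0=f$, with the following properties.*

(a) *$f^1$ is holomorphic on $M$.*

(b) *Each $f^t$ equals $f$ on $\Lambda\times N$, and $f^1(\lambda,\cdot)$ has the same $k$-jet as $f(\lambda,\cdot)$ at every point of $N$.*

(c) *Each $f^t$ is holomorphic on $U_0$, and is within $\varepsilon$ of $f$ on $\Lambda\times K$. If $G$ is trivial, then $d(f^t,f)<\varepsilon$ on all of $\Lambda\times U_0$, the distance being measured in $E$.*

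We shall deduce it from a statement about tubes, whose proof is postponed to section 5.

**Theorem 4.3.** *In the setting of section 3 consider tubes*
$$T=T(K,s),\qquad T'=T(L,s'),\qquad T''=T(K\cap V,s),$$
*where $L\subset K$ and $s'\le s$. Let $h\colon E\to B$ be an Oka map and $g\colon T\to B$ tame. Let $f'\colon T'\to E$ and $f''\colon T''\to E$ be tame lifts of $g$ that agree over $V$ on an enlargement of $T'\cap T''$. Suppose $f\colon T\to E$ is a continuous lift, equal to $f'$ on $T'$ and to $f''$ on $T''$.*

*Then for every $\varepsilon>0$ there is a homotopy of lifts $f^t\colon T\to E$, from $f$ to the restriction of a tame lift, such that each $f^t$ equals $f$ on $T''$, satisfies $d(f^t,f)<\varepsilon$ on $T'$, and is holomorphic in $(z,w)$ on the interior of $T'$.*

*Proof of Theorem 4.2.* **Step 1: making $N$ linear.** By Theorem 4.1c there is a holomorphic retraction $\sigma$ of a pseudoconvex open set $\Omega_0$ on $M$. Here $\Omega_0$ lies in a Banach space $X_1$ with a basis. The set $K$ is holomorphically convex in $\Omega_0$, because $M$ is the zero set of $x-\sigma(x)$. Pulling back the other data by $\sigma$, we may assume $M=\Omega_0$.

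Let $N=\varphi^{-1}(0)$. Replacing $\varphi$ by $\varphi^{\otimes(k+1)}$, with values in a projective tensor power, we arrange that its $k$-jet vanishes on $N$. The range of $\varphi$ is separable, so we may take it to lie in $X_2=C[0,1]$.

The function equal to $-\log\|\varphi\|$ off $U$ and to $0$ on $U$ is locally bounded. Dominate it by a continuous plurisubharmonic $v$, and set
$$\Omega=\{(x_1,x_2)\in\Omega_0\times X_2:\ \|x_2-\varphi(x_1)\|<e^{-v(x_1)}\}\subset X=X_1\oplus X_2 .$$
This set is pseudoconvex, and $(x_1,0)\in\Omega$ implies $x_1\in U$. Pull back $P,g,f,U$ by the projection $\Omega\to\Omega_0$. Replace $N$ by $\Omega\cap X_1$. Replace $K$ by the graph of $\varphi|K$, which is holomorphically convex in $\Omega$.

Suppose $f^t$ solves this new problem with $k=0$. Then $f^t(\lambda,x_1,\varphi(x_1))$ solves the original one. The jet condition holds because $f^1(\lambda,x_1,0)=f(\lambda,x_1)$ for $x_1$ near $\varphi^{-1}(0)$.

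We therefore assume $M=\Omega$, $N=\Omega\cap X_1$, and $k=0$. Interlacing bases of $X_1$ and $X_2$ gives a basis of $X$, whose projections $\pi_n$ preserve $X_1$.

**Step 2: a radius function.** There is a continuous plurisubharmonic $u$ on $\Omega$ such that $u<0$ on $K$ and $\{u\le0\}\subset U$. If $K$ is empty, take $u=1$. Otherwise let $C$ be the closed convex hull of $K$. Put $d_\Omega(x)=\min\{1,\operatorname{dist}(x,X\setminus\Omega)\}$ and $d_0=\frac12\min_Kd_\Omega$. The set $\{x\in C: d_\Omega(x)\ge d_0\}\setminus U$ is compact. Hence there are finitely many $\varphi_j\in\mathcal O(\Omega)$ such that $\max_j|\varphi_j|$ is greater than $1$ on this set and less than $1$ on $K$. By compactness of $C$,
$$u=\max\big\{\max_j|\varphi_j|-1,\ \log(d_0/d_\Omega),\ \operatorname{dist}(\cdot,C)-\eta\big\}$$
will do when $\eta>0$ is small. Put $A=N\cup\{u\le0\}$. This is a closed subset of $\Omega$ contained in $U$.

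The obstruction to a holomorphic connection on $P$ lies in the first cohomology of the Banach bundle $\operatorname{Hom}(X,\operatorname{ad}P)$. By Theorem 4.1b a connection exists. When the segment $[x,y]$ lies in $\Omega$, let $\tau(y,x)\colon P_x\to P_y$ be parallel transport along it. It depends holomorphically on $(x,y)$, and it acts on the associated bundles.

Consider an open ball $\Delta\subset\Omega$ with center $x$ and radius at most $1$. In a trivialization of $P|\Delta$, the transports between points of $\Delta$ form a set $O\subset G$, and $g,f$ become maps to $B,E$. Call $\Delta$ *admissible* if for some trivialization the following hold.

(i) The sets $O\cdot O\subset G$ and $O\cdot g(\Delta)\subset B$ are small.

(ii) If $x\in A$, then $\Delta\subset U$, and each point of $\Lambda$ has a neighborhood $\Lambda'$ for which $O\cdot f(\Lambda'\times\Delta)\subset E$ is small.

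Smaller concentric balls inherit admissibility. By continuity, and by compactness of $\Lambda$, the supremum of the admissible radii at $x$ is locally bounded away from $0$. So Theorem 4.1a provides a continuous plurisubharmonic $v_1$ for which the radius $e^{-v_1(x)}$ is admissible at every $x$.

Let $r(x)$ be the distance from $(x,0)$ to the complement of the pseudoconvex set $\{(y,t)\in\Omega\times\mathbb C:|t|<e^{-v_1(y)}\}$, in the norm $\|y\|+|t|$. Then $r\le1$ is Lipschitz with constant $1$, and $-\log r$ is plurisubharmonic. The ball $\Delta_x$ of radius $r(x)$ about $x$ is admissible.

**Step 3: the exhaustion.** Put
$$D_n=\Omega\cap\pi_nX,\qquad V_n=D_n\cap X_1,\qquad W_n=\operatorname{Ker}\pi_n,\qquad N_n=\Omega\cap\pi_n^{-1}X_1 .$$
Then $N\subset N_n\subset N_{n-1}$. For $n\ge2$ the sets
$$\begin{aligned}
K_n&=\{z\in D_n:\ \|z\|\le2n,\ \ r(z)\ge1/(2n)\},\\
L_n&=\{z\in D_n:\ \|z\|\le n-1,\ \ r(z)\ge1/(n-1),\ \ \|z-\pi_{n-1}z\|\le r(z)/8\}
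\end{aligned}$$
are compact. They are holomorphically convex in $D_n$, being defined by plurisubharmonic inequalities. With respect to $D_n,V_n,W_n$, and $r$, form the tubes
$$T_n=T(K_n,1/2),\qquad T_n'=T(L_n,1/8),\qquad T_n''=T(K_n\cap V_n,1/2).$$
We view them in $\Lambda\times\Omega$ by writing $x=z+w$.

If $(\lambda,x)\in T_n'$ and $z=\pi_nx$, then
$$r(\pi_{n-1}x)\ge\tfrac78r(z),\qquad \|x-\pi_{n-1}x\|\le\tfrac14r(z)\le\tfrac27r(\pi_{n-1}x),\qquad\|\pi_{n-1}x\|\le n-\tfrac78 .$$
Hence, for $n\ge3$, some enlargement of $T_n'$ is contained in $T_{n-1}$.

The $\pi_n$ are uniformly bounded and converge to the identity uniformly on compact sets. So every compact subset of $\Omega$ has a neighborhood whose product with $\Lambda$ lies in $T_n'$ for all large $n$. Choose $n_0\ge2$ and a neighborhood $U_0$ of $K$ such that $\Lambda\times U_0\subset T_n'$ for $n\ge n_0$, and $u<0$ on $\pi_{n_0}U_0$. Replace $L_{n_0}$ by $L_{n_0}\cap\{u\le0\}$. The new $T'_{n_0}$ still contains $\Lambda\times U_0$.

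Let $E_n\to B_n$ be the restriction of $E_P\to B_P$ over $D_n$. This is a map of finite dimensional manifolds. It is locally of the form $\mathrm{id}\times h$, hence an Oka map. On
$$\Omega_n=\{x:\ \pi_nx\in D_n,\ \|x-\pi_nx\|<r(\pi_nx)\}\subset\Omega$$
put $\tau_n(x)=\tau(\pi_nx,x)$. Then $f\mapsto\tau_nf$ identifies lifts of $g$ on subsets of $\Omega_n$ with lifts of $\tau_ng\colon\Omega_n\to B_n$ to $E_n$.

The part of a slight enlargement of $T_n$ over a small neighborhood of $z\in K_n$ lies in $\Lambda\times\Delta_z$. So Lemma 3.4, with (i) and (ii), shows that
$$\tau_ng\ \text{is tame on }T_n,\qquad\tau_nf\ \text{is tame on }T_n'',\qquad\tau_{n_0}f\ \text{is tame on }T'_{n_0}. \tag{4.1}$$

Next let $n>n_0$. Let $I_n$ be the finite dimensional manifold of $G$-isomorphisms $P_{z'}\to P_z$, where $z'\in D_{n-1}$ and $z\in D_n$. Define $\kappa_n=\tau_n\tau_{n-1}^{-1}\colon T_n'\to I_n$. Over a small neighborhood of $z\in L_n$, the points $x,\pi_nx,\pi_{n-1}x$ all lie in $\Delta_z$. By (i) and Lemma 3.4, $\kappa_n$ is tame. It follows that for a family $e$ of lifts,
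$$\text{if }\tau_{n-1}e\text{ is tame on }T_{n-1},\text{ then }\tau_ne\text{ is tame on }T_n'. \tag{4.2}$$
Indeed, write $\kappa_n=F_1a_1$ and $\tau_{n-1}e=F_2a_2$, with $a_j$ mapping into Stein manifolds $S_j$ and $F_1$ a submersion. The pairs $(s_1,s_2)$ for which $F_1(s_1)$ and $F_2(s_2)$ lie over the same point of $D_{n-1}$ form a closed submanifold $S\subset S_1\times S_2$. On an enlargement of $T'_n$, the map $\tau_ne$ is the composition of $(a_1,a_2)$, which is regular into $S$, with $(s_1,s_2)\mapsto F_1(s_1)F_2(s_2)$.

**Step 4: the induction.** Starting with $f_{n_0-1}=f$, we construct families of lifts $f_n$ on $\Omega$, $n\ge n_0$. They will satisfy $f_n=f$ on $\Lambda\times N_n$, and $\tau_nf_n|T_n$ will be the restriction of a tame lift.

Suppose $f_{n-1}$ is given. By (4.1) and (4.2), the lifts $f'=\tau_nf_{n-1}$ on $T_n'$ and $f''=\tau_nf$ on $T_n''$ are tame. They agree over $V_n$, because $N_n\subset N_{n-1}$. So Theorem 4.3 applies to $\tau_nf_{n-1}|T_n$.

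By Proposition 2.3a the resulting homotopy extends to a homotopy of lifts on $\Lambda\times\Omega_n$ that starts at $\tau_nf_{n-1}$ and is constant on $N_n$. Transport it back by $\tau_n^{-1}$. Then replace $t$ by $t\chi(x)$, where $\chi\colon\Omega\to[0,1]$ is continuous, equals $1$ on $T_n$, and has support in $\Omega_n$. We obtain a homotopy $f_n^t$ on all of $\Lambda\times\Omega$, from $f_{n-1}$ to a family $f_n$ with the required properties. It is constant on $\Lambda\times N$, and holomorphic on the interior of $T_n'$.

For $n_0\le m\le n$ we have $\tau_m=\kappa_{m+1}^{-1}\cdots\kappa_n^{-1}\tau_n$ on $T_m'\cap\dots\cap T_n'$. The sets $\kappa_j(T_j')$ and $\tau_nf_{n-1}(T_n')$ are relatively compact. Fix $\varepsilon'>0$. By uniform continuity, a sufficiently close approximation in Theorem 4.3 ensures that
$$d(\tau_mf_n^t,\tau_mf_{n-1})<2^{-n}\varepsilon'\quad\text{on }T_m'\cap\dots\cap T_n',\qquad n_0\le m\le n. \tag{4.3}$$

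Run the homotopies $f_n^t$ one after another, on intervals that fill $[0,1)$. Every point of $\Omega$ has a neighborhood $U_1$ with $\Lambda\times U_1\subset\bigcap_{n\ge m}T_n'$ for some $m$. On this set, by (4.3), the concatenated homotopy transported by $\tau_m$ converges uniformly in $E_m$ as $t\to1$. It therefore extends continuously to $t=1$, and the limit $f^1$ is a holomorphic family of lifts.

Properties (a) and (b), and holomorphy on $U_0$, are now clear. Moreover $d(\tau_{n_0}f^t,\tau_{n_0}f)<\varepsilon'$ on $\Lambda\times U_0$. Since $f(\Lambda\times K)$ is compact, this gives the approximation on $\Lambda\times K$ when $\varepsilon'$ is small. If $G$ is trivial, we use the product metric on $E_{n_0}=D_{n_0}\times E$, and the same estimate gives the rest of (c). ∎

## 5. The proof of Theorem 4.3

The three tame maps $g,f',f''$ factor through three unrelated Stein manifolds. The relations between them hold only on the images of the tubes. The main task is to produce a single finite dimensional manifold on which these relations hold identically.

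**Step 1: compatible factorizations.** Write
$$g=Fa,\qquad f'=F'a',\qquad f''=F''a'',$$
where $a,a',a''$ map into closed submanifolds $S\subset\mathbb C^k$, $S'\subset\mathbb C^{k'}$, $S''\subset\mathbb C^{k''}$, and $F',F''$ are submersions. Extend $F$ to a neighborhood of $S$ by a holomorphic retraction. By Lemma 3.1b we can replace $a''$ by a regular map $T\to\mathbb C^{k''}$ without changing it over $V$. From now on $f''=F''a''$ is used only over $V$.

Let $\rho',\rho'',\rho$ be the maps that Lemma 2.2 associates with the submersions $hF',hF'',F'$, respectively. Write $\mathbf y=(y,y',y'')\in\mathbb C^{k+k'+k''}$, and introduce the closed analytic sets
$$\begin{aligned}
\Gamma'&=\{(y,y')\in S\times S':\ hF'(y')=F(y)\},\\
\Gamma''&=\{(y,y'')\in S\times S'':\ hF''(y'')=F(y)\},\\
\Gamma&=\{\mathbf y\in S\times S'\times S'':\ (y,y'')\in\Gamma'',\ F'(y')=F''(y'')\}.
\end{aligned}$$
Near these three sets, respectively, define the holomorphic maps
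$$\begin{aligned}
R'(y,y')&=F'\rho'(y',F(y)),\\
R''(y,y'')&=F''\rho''(y'',F(y)),\\
\theta(\mathbf y)&=\rho(y',R''(y,y''))-y' .
\end{aligned}$$
Then $hR'=hR''=F(y)$. Also $R'=F'(y')$ on $\Gamma'$, $R''=F''(y'')$ on $\Gamma''$, and $\theta=0$ on $\Gamma$.

The point $y'+\theta(\mathbf y)$ lies in $S'$. It is mapped by $F'$ to $R''(y,y'')$, hence by $hF'$ to $F(y)$, and so it is fixed by $\rho'(\cdot,F(y))$. Therefore, on a neighborhood $O$ of $\Gamma$,
$$R'(y,y'+\theta(\mathbf y))=R''(y,y''). \tag{5.1}$$

The map $\mathbf a=(a,a',a'')$ is regular on $T'$, and over $V$ it takes values in $\Gamma$. By Lemma 3.1a choose a model map $\Phi_1$ and a holomorphic map $q_1$ on $D_{\Phi_1}$ with $|q_1\Phi_1-\mathbf a|<\delta_1$ on $T'$. The compact set
$$C_1=\{(\zeta_1,\mathbf y):\ \zeta_1\in\hat T'_{\Phi_1},\ |\mathbf y-q_1(\zeta_1)|\le\delta_1\}$$
is holomorphically convex and contains $(\Phi_1,\mathbf a)(T')$. The hull of $\mathbf a(T'\cap T'')$ lies in $\Gamma$. So if $\delta_1$ is small, Lemma 3.2 and (H) show that $\mathbf y\in O$ at all points of $C_1$ over $V$. Choose a Stein neighborhood $O_1$ of $C_1$ with the same property. By Cartan's extension theorem there is a holomorphic $\Theta\colon O_1\to\mathbb C^{k'}$ that equals $\theta(\mathbf y)$ over $V$.

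The map $b=\Theta(\Phi_1,\mathbf a)$ is regular on $T'$ and vanishes over $V$. Put $J=(\Phi_1,\mathbf a,b)$ and
$$R(\zeta_1,\mathbf y,\beta)=R'\big(y,\ y'+\Theta(\zeta_1,\mathbf y)-\beta\big).$$
Then $R$ is holomorphic near the compact set
$$C_2=\{(\zeta_1,\mathbf y,\beta):\ (\zeta_1,\mathbf y)\in C_1,\ (y,y')\in\Gamma',\ \beta=\Theta(\zeta_1,\mathbf y)\}.$$
This set contains $J(T')$, and it is holomorphically convex by the Oka–Weil theorem. Using (5.1) we find
$$hR=F(y),\qquad RJ=f',\qquad R(\zeta_1,\mathbf y,0)=R''(y,y'')\ \text{ over }V. \tag{5.2}$$

**Step 2: the finite dimensional model.** Everything constructed so far now stays fixed. Given $\delta>0$, Lemma 3.1a provides a refinement $\Phi$ of $\Phi_1$ and holomorphic maps $q,q',q'',p$ on $D_\Phi$ such that $p$ vanishes over $V$ and
$$|q\Phi-a|,\ |q''\Phi-a''|<\delta\ \text{ on }T,\qquad |q'\Phi-a'|,\ |p\Phi-b|<\delta\ \text{ on }T'.$$
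We retain the first two errors as additional variables $\mathbf v=(v,v'')$. Let
$$\mathcal D=D_\Phi\times\mathbb C^{k+k''},\qquad Q=\{\mathbf v:\ |v|\le\delta,\ |v''|\le\delta\},$$
and let $\hat V$ be the part of $\mathcal D$ over $V$. The compact sets
$$Z=\hat T_\Phi\times Q,\qquad Z'=\hat T'_\Phi\times Q,\qquad Z''=Z\cap\hat V$$
are holomorphically convex in $\mathcal D$. The regular map
$$\Psi=(\Phi,\ a-q\Phi,\ a''-q''\Phi)$$
sends $T,T',T''$ into $Z,Z',Z''$, respectively.

Let $\zeta_1$ denote the projection of $\zeta\in D_\Phi$ to $D_{\Phi_1}$, and define on $\mathcal D$
$$\hat J(\zeta,\mathbf v)=\big(\zeta_1,\ q(\zeta)+v,\ q'(\zeta),\ q''(\zeta)+v'',\ p(\zeta)\big).$$
If $\delta$ is small, then
$$\hat g=F(q+v),\qquad\hat f'=R\hat J,\qquad\hat f''=R''(q+v,\,q''+v'')$$
are defined and holomorphic near $Z$, $Z'$, $Z''$, respectively. This follows from (H) and three observations, in which the implied constants do not depend on $\Phi$.

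- $Z$ is the hull of $\Phi(T)\times Q$. On the latter set $q+v$ is within $O(\delta)$ of $a(T)$, whose hull lies in $S$.
- $Z'$ is the hull of $\Phi(T')\times Q$. On the latter set $\hat J$ is within $O(\delta)$ of $C_2$.
- By Lemma 3.2, $Z''$ is the hull of $\Phi(T'')\times Q$. On the latter set $(q+v,q''+v'')$ is within $O(\delta)$ of $(a,a'')(T'')$, whose hull lies in $\Gamma''$.

By (5.2), $\hat f'$ and $\hat f''$ are lifts of $\hat g$, and they agree on $\hat V$ near $Z'\cap Z''$. Further, $\hat g\Psi=g$ on an enlargement of $T$, and $\hat f''\Psi=f$ on $T''$.

On $T'$ the maps $J$ and $\hat J\Psi$ differ by $O(\delta)$. They have the same components $\zeta_1,y,y''$, and over $V$ both have $\beta=0$. By (5.2), for small $\delta$ the maps
$$R\big((1-t)J+t\hat J\Psi\big),\qquad0\le t\le1,$$
form a homotopy of lifts of $g$ on $T'$, from $f'$ to $\hat f'\Psi$. It is holomorphic in $(z,w)$, constant on $T'\cap T''$, and stays within $\varepsilon/2$ of $f'$. By Proposition 2.3a it extends to a homotopy of lifts on $T$ that starts at $f$ and is constant on $T''$. Replacing $f$ by the end of this homotopy, we can assume
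$$f=\hat f'\Psi\ \text{ on }T',\qquad f=\hat f''\Psi\ \text{ on }T''. \tag{5.3}$$

**Step 3: a continuous lift on the model.** Let $T_0=\Lambda\times K\times\{0\}$. The map $\Psi$ sends $T_0$ homeomorphically on a set
$$Z_0=\{(\lambda,z,0,\mathbf v_0(\lambda,z)):\ \lambda\in\Lambda,\ z\in K\}\subset Z .$$
By Lemma 3.2 the homotopies
$$(\lambda,z,w)\mapsto(\lambda,z,tw),\qquad(\zeta,\mathbf v)\mapsto\big(t\cdot\zeta,\ t\mathbf v+(1-t)\mathbf v_0(\lambda,z)\big)$$
satisfy the hypothesis of Proposition 2.3b, for the pairs
$$T_0\cup T'\cup T''\subset T\qquad\text{and}\qquad Z_0\cup Z'\cup Z''\subset Z .$$

Now $Z'$ lies over $L$ and $Z''$ lies over $V$. So by (5.3) the lifts $f(\Psi|T_0)^{-1}$, $\hat f'$, and $\hat f''$ fit together to a lift of $\hat g$ on $Z_0\cup Z'\cup Z''$. Extend it to a lift $\hat f$ on $Z$. Then $\hat f\Psi=f$ on $T_0\cup T'\cup T''$. Again by Proposition 2.3b,
$$f\text{ and }\hat f\Psi\text{ are joined by a homotopy of lifts that is constant on }T'\cup T''. \tag{5.4}$$

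Extend $\hat f$ by $\hat f''$ to a compact neighborhood of $Z''$ in $\hat V$, and then to a lift of $\hat g$ on a neighborhood of $Z$ in $\mathcal D$. Let $\chi$ be a cutoff function, equal to $1$ near $Z'$ and supported very close to $Z'$. Replace $\hat f$ by $[\hat f,\hat f']_\chi$, see (2.1). The homotopy $[\hat f,\hat f']_{t\chi}$ is constant on $Z'$ and on $\hat V$, so (5.4) remains true.

**Step 4: conclusion.** On a small Stein neighborhood $\mathcal S$ of $Z$, the lift $\hat f$ is now continuous, holomorphic near $Z'$, and holomorphic on $\mathcal S\cap\hat V$. Since $h$ is an Oka map, there is a homotopy of lifts $\hat f^t$ on $\mathcal S$, from $\hat f$ to a holomorphic $\hat f^1$. It can be chosen constant on $\mathcal S\cap\hat V$, holomorphic near $Z'$, and within $\varepsilon/2$ of $\hat f$ on $Z'$.

Follow the homotopy (5.4) by $\hat f^t\Psi$. The final map $\hat f^1\Psi$ is a tame lift of $g$, because $\Psi\colon T\to\mathcal S$ is regular and $\hat g\Psi=g$. Together with the homotopy of Step 2, this gives all that Theorem 4.3 requires. ∎

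## 6. Spaces of holomorphic maps

We keep the notation of Theorem 4.2, and give spaces of maps the compact–open topology.

**Theorem 6.1.** *Over a Stein Banach manifold $M$, the inclusion of the space of holomorphic lifts of $g$ into the space of continuous lifts is a weak homotopy equivalence. In particular, $\mathcal O(M,Y)\hookrightarrow C(M,Y)$ is a weak homotopy equivalence for every Oka manifold $Y$.*

*Proof.* As $M$ is metrizable, continuous maps from $\Lambda$ to the space of lifts are the same as families of lifts. Consider a family $f$ parametrized by the closed unit ball of $\mathbb R^l$, whose members are holomorphic for parameters on the boundary. We must deform it to a holomorphic family, keeping the boundary fixed.

For $l=0$ this is Theorem 4.2. For $l\ge1$, that case and homotopy extension let us assume that $f(0,\cdot)$ is holomorphic as well. Let $\chi\colon\mathbb R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. Pull back $P$ and $g$ to the Stein manifold $M\times\mathbb C$, and consider there the family
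$$(\lambda,x,\zeta)\mapsto f\big(\chi(\operatorname{Re}\zeta)\lambda,\,x\big),\qquad\lambda\in S^{l-1}.$$
It is holomorphic near $N=M\times\{0,1\}$. By Theorem 4.2 it can be deformed to a holomorphic family, keeping it fixed on $N$. Restricting to $\zeta\in[0,1]$, and regarding $(\zeta,\lambda)$ as polar coordinates, we obtain the deformation of the radially reparametrized family $f$. The reparametrization itself is homotopic to the identity, relative to the boundary. ∎

The automorphism group of a compact complex manifold is a finite dimensional complex Lie group, by the theorem of Bochner and Montgomery. Hence Theorems 4.2 and 6.1 apply to sections of every holomorphic fiber bundle over $M$ with compact Oka fiber.

**Theorem 6.2.** *Let $N$ be a closed direct submanifold of a Stein Banach manifold $M$, and let $Y$ be an Oka manifold. Suppose $f\colon\Lambda\times M\to Y$ is continuous and each $f(\lambda,\cdot)|N$ is holomorphic. Then $f$ is homotopic, relative to $\Lambda\times N$, to a family holomorphic on $M$. In particular, a holomorphic map $N\to Y$ extends holomorphically to $M$ if and only if it extends continuously.*

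*Proof.* The manifold $N$ is a closed direct submanifold of the pseudoconvex set in which $M$ is embedded. By Theorem 4.1c it is a zero set, and there is a holomorphic retraction $\sigma$ of a neighborhood on it. Let $\chi$ be a cutoff function, equal to $1$ near $N$ and supported sufficiently close to $N$. Then $[f,f\sigma]_{t\chi}$ deforms $f$, relative to $\Lambda\times N$, to a family holomorphic near $N$. Now apply Theorem 4.2. ∎

A holomorphic family $\Lambda\times M\to Y$ is the same thing as a holomorphic map from $M$ to the Banach manifold $C(\Lambda,Y)$. So Theorems 4.2 and 6.2 also apply to these infinite dimensional targets, for example to the space of continuous loops in an Oka manifold.

The class of finite dimensional targets cannot be enlarged. Indeed, suppose the approximation in Theorem 4.2 holds for maps $l^2\to Y$. A map holomorphic near a compact convex set in $\mathbb C^n$ agrees near that set with a continuous map $\mathbb C^n\to Y$. Composing with the projection $l^2\to\mathbb C^n$, approximating, and restricting to $\mathbb C^n$ shows that $Y$ is Oka.

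Some hypothesis on the Banach space is necessary, too. By Dineen's theorem [Di], every entire function on $l^\infty$ is bounded on the discrete set $N$ of coordinate unit vectors. Hence Theorem 6.2 fails for $M=l^\infty$, already with $Y=\mathbb C$.

We do not know whether Theorem 4.2 holds for bundles with noncompact Oka fiber and arbitrary transition maps. Our proof uses the finite dimensional structure group to obtain (4.1) and (4.2).
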